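# The sharp growth in $p$ of the dimension-free constants for maximal Riesz transforms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kucharski, Wróbel and Zienkiewicz proved that maximal Riesz transforms of order $k$ are controlled in $L^p(\mathbb R^d)$ by the corresponding Riesz transforms, uniformly in $d$. For every $k$ we determine the exact order of the best constant as $p\to1$ and as $p\to\infty$, in both the scalar and the $\ell^2$-valued inequality. The answer contains logarithmic factors, and near $p=1$ it depends on the parity of $k$. The main step is a dimension-free Fefferman–Stein inequality for Euclidean balls with the optimal growth in $p$.

## 1. Introduction

Let $P$ be a homogeneous harmonic polynomial of degree $k\ge1$ on $\mathbb R^d$. Put
$$R_P^tf(x)=\frac{\Gamma(\frac{d+k}2)}{\pi^{d/2}\Gamma(\frac k2)}\int_{|y|>t}\frac{P(y)}{|y|^{d+k}}f(x-y)\,dy,\qquad R_Pf=\lim_{t\to0}R_P^tf,\qquad R_P^*f=\sup_{t>0}|R^t_Pf|.$$
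For $1<p<\infty$ write $p'=p/(p-1)$ and $p^*=\max(p,p')$. Let $\mathsf V_k(p)$ be the least constant such that
$$\Big\|\Big(\sum_i|R_{P_i}^*f_i|^2\Big)^{1/2}\Big\|_p\le \mathsf V_k(p)\Big\|\Big(\sum_i|R_{P_i}f_i|^2\Big)^{1/2}\Big\|_p$$
for all dimensions $d$, all finite families of such polynomials $P_i$ of degree $k$, and all $f_i\in L^p(\mathbb R^d)$. Let $\mathsf A_k(p)$ be the least constant when all the $f_i$ are equal, and $\mathsf B_k(p)$ the least constant when the sum has one term. Thus $\mathsf B_k\le \mathsf A_k\le \mathsf V_k$.

### Previous results

Mateu, Orobitg, Pérez and Verdera [MV, MOPV, MOV] proved the scalar inequality with a constant depending on $d$. The first dimension-free bound, for $k=1$ and $p=2$, is due to Kucharski and Wróbel [KW].

For odd $k$, the main theorem of Kucharski, Wróbel and Zienkiewicz [KWZ1] is $\mathsf A_k(p)\lesssim_k(p^*)^{3+k/2}$, and its proof bounds $\mathsf V_k(p)$. In [KWZ2] they treated all $k$ and obtained
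$$\mathsf V_k(p)\lesssim_k(p^*)^{5/2+k/2},\qquad \mathsf B_k(p)\lesssim_k (p^*)^{2+k/2}.\tag{1.1}$$
(Both papers assume $d\ge k$.) To my knowledge these are the best published rates for general $k$.

For $k=1,2$ the relevant kernel is positive, and $\mathsf B_k(p)$ is known to be bounded for $p\ge2$. In particular, Liu, Melentijević and Zhu [LMZ] showed that $\mathsf B_1(p)\le(2+1/\sqrt2)^{2/p}$ in that range. Positivity fails for $k\ge3$ [KKW].

In 2026, Kucharski and Kwaśnicki [KK] gave a shorter proof of dimension-freeness and extended it to $\ell^r$-valued functions. Cao, Liu, Si and Yan [CLSY] gave another proof for $k=1$. These theorems do not specify the dependence on $p$.

### New results

Write $x_+=\max(x,0)$ and define
$$\Lambda_k(p)=\begin{cases}p'\,\big(p'/\log p'\big)^{k/2-1},&1<p\le2,\ k\text{ even},\\[2pt] (p')^2\,\big(p'/\log p'\big)^{(k/2-2)_+},&1<p\le 2,\ k\text{ odd},\\[2pt] \big(p/\log p\big)^{(k/2-1)_+},&2<p<\infty.\end{cases}$$

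**Theorem 1.** *For every $k\ge1$ and $1<p<\infty$,*
$$\mathsf B_k(p)\asymp\Lambda_k(p),\qquad \mathsf V_k(p)\asymp\sqrt p\,\Lambda_k(p),$$
*with implicit constants depending only on $k$.*

For example, when $k\ge4$ the exponent $k/2+5/2$ in (1.1) drops to $k/2$ as $p\to1$ and to $k/2-1/2$ as $p\to\infty$. There is a further logarithmic gain, and the resulting rates are optimal.

For the constant in the main theorem of [KWZ1], Theorem 1 gives $\mathsf A_k(p)\asymp\Lambda_k(p)$ when $p\le2$, and $\Lambda_k(p)\lesssim \mathsf A_k(p)\lesssim\sqrt p\,\Lambda_k(p)$ when $p>2$. We do not decide how much of the factor $\sqrt p$ is needed when all the $f_i$ coincide.

Let $M$ be the centred Hardy–Littlewood maximal operator over Euclidean balls.

**Theorem 2.** *For $1<r<\infty$ there is a constant $C_r$ such that, for all $d\ge1$ and $1<p<\infty$,*
$$\Big\|\Big(\sum_i(Mf_i)^r\Big)^{1/r}\Big\|_p\le C_r\,p'\,p^{1/r}\Big\|\Big(\sum_i|f_i|^r\Big)^{1/r}\Big\|_p .$$
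*In particular, $\|Mf\|_p\le C\frac p{p-1}\|f\|_p$ with an absolute constant $C$.*

These are the optimal rates already for $d=1$. Stein and Strömberg [SS] proved the scalar bounds $C_p$ and $C\sqrt d\,p'$. Deleaval and Kriegler [DK] proved the vector-valued bound with some constant $C_{p,r}$.

For recent work at $p=1$, see [W, LD]. The paper [LD] includes a dimension-free inequality under an integrability assumption slightly stronger than $L^1$, which I have not compared in detail with the scalar case of Theorem 2. No dimension-free weak $(1,1)$ bound is claimed here.

### Method

As in [KK], we express the operators through spherical means. We then decompose according to the frequency $\lambda$ in the variable $\log(\text{radius})$.

Lieb's theorem on Gaussian kernels shows that the piece of frequency $\lambda$ is very small on $L^q$ when $q^*\le c\min(d,\lambda^{3/2})$ (Section 3). This smallness pays for a Calderón–Zygmund argument whose consecutive heights have ratio $d^{cd}$ (Section 4). The logarithm of that ratio cancels a Hörmander constant of size $\lambda\log d$, and Theorem 2 follows. Sections 5–8 deduce Theorem 1.

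## 2. Preliminaries

Fix $k\ge1$ and $r\in(1,\infty)$. **Implicit constants depend only on $k$ and $r$.** For Theorem 2, take $k=1$.

For a finite sequence $f=(f_i)$ put $|f|_r=(\sum_i|f_i|^r)^{1/r}$ and $\|f\|_{p,r}=\||f|_r\|_p$. Operators act on each coordinate. We write $\|T\|_{p,r}$ for the corresponding operator norm and $\|T\|_p\le\|T\|_{p,r}$ for the scalar one. The mean of $f$ over a set $E$ is $\langle f\rangle_E$.

"Interpolation" means the Riesz–Thorin theorem for mixed norms [BP]. We apply it only to suprema of moduli of linear operators, which we regard as $\ell^\infty$-valued linear operators after restricting to finite index sets.

Let $\mathcal A_tf(x)$ be the mean of $f$ over the sphere of radius $t$ about $x$, and let $\omega$ be the area of the unit sphere. For $\chi\in L^1(\mathbb R)$ define
$$T_t^\chi f=\int_{\mathbb R}\chi(v)\mathcal A_{te^v}f\,dv=K_t^\chi*f,\qquad K_t^\chi(x)=\frac{\chi(\log(|x|/t))}{\omega|x|^d},\qquad T_*^\chi f=\sup_{t>0}|T^\chi_tf|.$$
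The supremum is taken over rational $t$. For bounded $f$ this makes no difference, and by density it suffices to prove norm estimates for bounded, compactly supported $f$.

We have $\|K^\chi_t\|_1=\|\chi\|_1$, and
$$Mf=T_*^\beta|f|,\qquad \beta(v)=de^{dv}1_{v<0}.$$
For a finite measure $\mu$ on $\mathbb R$ we have $T_t^{\mu*\chi}=\int T^\chi_{te^v}\,d\mu(v)$. Hence
$$T_*^{\mu*\chi}f\le\|\mu\|\,T_*^\chi f.\tag{2.1}$$
If $\chi\in C_c^1$ and $|y|\le|x|/(2d)$, the mean value theorem gives
$$|K_t^\chi(x-y)-K_t^\chi(x)|\le 4\big(\|\chi'\|_\infty+d\|\chi\|_\infty\big)\frac{|y|}{\omega|x|^{d+1}}.\tag{2.2}$$

**Descent** (Stein's argument; see [SS, Kw]). For $m\le d$, the operator $\mathcal A_t$ is the average over all rotations of the spherical mean taken in an $m$-dimensional subspace. By Minkowski's inequality and Fubini's theorem, for fixed $\chi$ the norms of $T^\chi_*$ in dimension $d$ are at most those in dimension $m$. The same holds for square functions formed from the $T_t^\chi$.

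Fix an even function $\phi\ge0$ in $C_c^\infty(-\frac14,\frac14)$ with integral $1$. Put
$$\mathcal Nf=T_*^{1_{[-2,2]}}|f|,\qquad E_n=T^\phi_{e^n}\quad(n\in\mathbb Z).$$
Then
$$\|\mathcal N\|_p\lesssim p',\qquad \|\mathcal N\|_{p,r}\lesssim p'p^{1/r},\tag{2.3}$$
$$\Big\|\Big(\sum_i\Big(\sum_n|(E_n-E_{n+1})f_i|^2\Big)^{r/2}\Big)^{1/r}\Big\|_p\lesssim p^*\|f\|_{p,r},\tag{2.4}$$
and the constant in (2.3) is locally bounded in $r$.

By descent it suffices to know these inequalities for $d=1$, where they are classical. There $\mathcal Nf\lesssim Mf$, so (2.3) is the Hardy–Littlewood and Fefferman–Stein theorem ([FS], [G, Theorem 5.6.6]). The rate $p^{1/r}$ follows by duality from the inequality $\int (Mf)^rw\le C_r\int|f|^rMw$ of [FS]. Inequality (2.4) is the vector-valued Littlewood–Paley inequality [G, Theorem 5.6.1 and §6.1].

Set
$$N=\lceil 8r^*(k+6)\rceil,\qquad c_0=\frac1{N+2},\qquad \psi=\phi^{(N)}.$$
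Unless stated otherwise, $\lambda$ ranges over $\{2,4,8,\dots\}$. Put $\phi_\lambda(v)=\lambda\phi(\lambda v)$, $\psi_\lambda(v)=\lambda\psi(\lambda v)$, and
$$S_\lambda=T_*^{\psi_\lambda}.$$
Clearly $S_\lambda f\lesssim\lambda\,\mathcal Nf$.

Let $\eta_1\in C_c^\infty(-2,2)$ equal $1$ on $[-1,1]$, and let $\eta_\lambda(u)=\eta_1(u/\lambda)-\eta_1(2u/\lambda)$. With $\hat\chi(u)=\int\chi(v)e^{-iuv}dv$, let $\chi^{[\lambda]}$ be the function with Fourier transform $\eta_\lambda\hat\chi$, for $\lambda=1,2,4,\dots$. Then $\chi=\chi^{[1]}+\sum_\lambda\chi^{[\lambda]}$ in $L^1$.

**Lemma 2.1.** *Suppose $\hat\chi\in C^1$, and let $W(\lambda)=\sup_{\operatorname{supp}\eta_\lambda}(|\hat\chi|+\lambda|\hat\chi'|)$ for $\lambda=1,2,4,\dots$. Then*
$$T_*^{\chi^{[1]}}f\lesssim W(1)\,\mathcal Nf,\qquad T_*^{\chi^{[\lambda]}}f\lesssim W(\lambda)\,S_\lambda f\quad(\lambda\ge2).$$

*Proof.* We have $\hat\phi\ge\cos\frac12$ on $[-2,2]$. So $\hat\psi(u)=(iu)^N\hat\phi(u)$ does not vanish for $\frac12\le|u|\le2$. Thus $\chi^{[\lambda]}=\mu*\psi_\lambda$, where $\hat\mu(u)=\eta_\lambda(u)\hat\chi(u)/\hat\psi(u/\lambda)$.

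The function $\hat\mu(\lambda\,\cdot)$ is supported in $[-2,2]$ and has $C^1$ norm $\lesssim W(\lambda)$. By Cauchy–Schwarz and Plancherel, $\|\mu\|_1\lesssim W(\lambda)$. Now apply (2.1). For $\chi^{[1]}$, use $\phi$ in place of $\psi_\lambda$. ∎

## 3. High frequencies are small

We use the following case of Lieb's theorem [Li, Theorem 4.1].

> Let $\operatorname{Re}z>0$ and $1<q\le2$. The $L^q(\mathbb R)\to L^q(\mathbb R)$ norm of the operator $G$ with kernel $e^{-z(x-x')^2}$ is the supremum of $\|Gg\|_q/\|g\|_q$ over the Gaussians $g(x)=e^{-\zeta x^2}$ with $\zeta\in\mathbb C$, $\operatorname{Re}\zeta>0$.

**Lemma 3.1.** *For $y\in\mathbb R$, let $G_y$ be convolution on $\mathbb R^d$ with $\pi^{-d/2}e^{-(1+iy)|x|^2}$. For $1<q<\infty$,*
$$\|G_y\|_q\le(1+q^*y^2/2)^{-d/(2q^*)}.$$

*Proof.* By duality we may assume $q\le2$. Acting in one variable at a time, we may assume $d=1$. Let $z=1+iy$, $\zeta=\alpha+i\gamma$ with $\alpha>0$, and $g=e^{-\zeta x^2}$. Then
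$$G_yg=(z+\zeta)^{-1/2}\exp\Big(-\frac{z\zeta}{z+\zeta}x^2\Big).$$
Put $s=1+\alpha$, $X=|z+\zeta|^2=s^2+(y+\gamma)^2$ and $Y=s+y^2+\gamma^2/\alpha$. Then $\operatorname{Re}\frac{z\zeta}{z+\zeta}=\alpha Y/X$, and Cauchy–Schwarz gives $X\le sY$. With $\theta=2/q'\in(0,1]$ we obtain
$$\Big(\frac{\|G_yg\|_q}{\|g\|_q}\Big)^4=\frac1X\Big(\frac XY\Big)^{2/q}=\frac1Y\Big(\frac XY\Big)^{1-\theta}\le\frac{s^{1-\theta}}{s+y^2}.$$
By the weighted AM–GM inequality,
$$s+y^2=(1-\theta)s+\theta(s+y^2/\theta)\ge s^{1-\theta}(1+y^2/\theta)^\theta.$$
Lieb's theorem completes the proof. ∎

**Lemma 3.2.** *If $q^*\le c_0d$, then $\|(t\partial_t)^N\mathcal A_tf\|_q\lesssim d^{N/2}\|f\|_q$ for all $t>0$.*

*Proof.* Let $\varrho(\tau)=\tau^{d/2-1}e^{-\tau}/\Gamma(d/2)$. In polar coordinates,
$$G_yf=\int_0^\infty e^{-iy\tau}\varrho(\tau)\mathcal A_{\sqrt\tau}f\,d\tau.$$
The bound in Lemma 3.1 increases with $q^*$, so $\|G_y\|_q\le(1+c_0d\,y^2/2)^{-(N+2)/2}$. Fourier inversion gives, for $0\le j\le N$,
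$$\|\partial_\tau^j(\varrho(\tau)\mathcal A_{\sqrt\tau}f)\|_q\le\int_{\mathbb R}|y|^j\|G_yf\|_q\,dy\lesssim d^{-(j+1)/2}\|f\|_q.$$

Take $\tau=d/2$. At this point $\varrho\asymp d^{-1/2}$ by Stirling's formula. Also $(\log\varrho)'=-2/d$, and $|(\log\varrho)^{(j)}|\lesssim d^{1-j}\le d^{-j/2}$ for $2\le j\le N$. Hence $|(1/\varrho)^{(j)}|\lesssim d^{(1-j)/2}$.

By Leibniz's rule, $\|\tau^j\partial_\tau^j\mathcal A_{\sqrt\tau}f\|_q\lesssim d^{j/2}\|f\|_q$ at $\tau=d/2$. Since $t\partial_t=2\tau\partial_\tau$ for $\tau=t^2$, the lemma holds at $t=\sqrt{d/2}$. By dilation it holds for all $t$. ∎

Put
$$m=m(\lambda,d)=\min(d,\lfloor\lambda^{3/2}\rfloor),$$
and note that $m\ge\min(d,\lambda)$.

**Proposition 3.3.** *If $q^*\le c_0m$, then $\|S_\lambda\|_{q,r}\lesssim\lambda^{-k}$.*

*Proof.* By descent we may assume $d=m$. Then $q^*\le c_0d$ and $d\le\lambda^{3/2}$. Write $T_t=T_t^{\psi_\lambda}$ and $U_nf=\sup_{e^n\le t\le e^{n+1}}|T_tf|$.

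*Step 1: one scale.* Integration by parts gives
$$T_tf=(-\lambda)^{-N}\int\phi_\lambda(v)\,\partial_v^N\mathcal A_{te^v}f\,dv.$$
The same formula holds for $t\partial_tT_tf$ with $-\phi_\lambda'$ in place of $\phi_\lambda$. Since $\sqrt d/\lambda\le\lambda^{-1/4}$, Lemma 3.2 and the fundamental theorem of calculus give $\|U_n\|_q\lesssim\lambda^{1-N/4}$.

*Step 2: all scales.* We use an almost-orthogonality argument in the spirit of [C]. Consider the map $(g_{i,n})\mapsto(U_ng_{i,n})$. By Step 1, its norm on $L^q(\ell^q_i(\ell^q_n))$ is $\lesssim\lambda^{1-N/4}$.

Put $\theta=1/(2r^*)$ and define $\rho$ by $1/r=\theta/q+(1-\theta)/\rho$. Then $\theta\le1/\rho\le1-\theta$. We have $\sup_nU_ng_{i,n}\lesssim\lambda\,\mathcal N(\sup_n|g_{i,n}|)$. So by (2.3), the norm of the map on $L^q(\ell_i^\rho(\ell_n^\infty))$ is $\lesssim\lambda q^*\le\lambda^3$. By interpolation, its norm on $L^q(\ell_i^r(\ell_n^{q/\theta}))$ is $\lesssim\lambda^{3-\theta N/4}\le\lambda^{-k-3}$.

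Let $L=\lceil(k+5)\log\lambda\rceil+4$ and $g_{i,n}=(E_{n-L}-E_{n+L})f_i$. Since $q/\theta\ge2$, inequality (2.4) yields
$$\Big\|\sup_nU_n(E_{n-L}-E_{n+L})f\Big\|_{q,r}\lesssim\lambda^{-k-3}Lq^*\|f\|_{q,r}\lesssim\lambda^{-k}\|f\|_{q,r}.$$

*Step 3: the remaining terms.* We claim that
$$U_n(f-E_{n-L}f)+U_nE_{n+L}f\lesssim\lambda^3e^{-L}\mathcal Nf.\tag{3.1}$$
By scaling, take $n=0$ and $1\le t\le e$. The kernel $K_t=K_t^{\psi_\lambda}$ has integral zero and is supported in $e^{-1/4}\le|x|\le e^{5/4}$. Also $e^L\ge e^4d$, which permits both of the following uses of (2.2).

The kernel of $T_t(I-E_{-L})$ is $\int(K_t(x)-K_t(x-y))K^\phi_{e^{-L}}(y)\,dy$. It is supported in $e^{-2}\le|x|\le e^2$, and its modulus is $\lesssim(\lambda^2+d\lambda)e^{-L}/(\omega|x|^d)$.

The kernel of $T_tE_L$ is $\int K_t(y)(K^\phi_{e^L}(x-y)-K^\phi_{e^L}(x))\,dy$. It is supported in $e^{L-2}\le|x|\le e^{L+2}$, and its modulus is $\lesssim de^{-L}/(\omega|x|^d)$.

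This proves (3.1). Finally, $\lambda^3e^{-L}\|\mathcal N\|_{q,r}\lesssim\lambda^5e^{-L}\le\lambda^{-k}$. ∎

## 4. Proof of Theorem 2

**Proposition 4.1.** *If $\lambda\le d$, then*
$$\|S_\lambda\|_{p,r}\lesssim\frac{\lambda p'}m\quad(1<p\le2),\qquad \|S_\lambda\|_{p,r}\lesssim\Big(\frac{\lambda p}m\Big)^{1/r}\quad(2\le p<\infty).$$

*Proof.* By descent we may assume $d=m$, so that $d^{2/3}\le\lambda\le d$. For bounded $d$ the claim follows from $S_\lambda f\lesssim\lambda\mathcal Nf$ and (2.3). So we assume that $d$ is large in terms of $k$ and $r$. Write $S=S_\lambda$, $T_t=T_t^{\psi_\lambda}$, $K_t=K_t^{\psi_\lambda}$, and
$$D=c_0d,\qquad H=d^{D/9}.$$
We may assume that $D\ge2r^*$, $\log d\ge4$ and $H\ge13^d$.

**Reduction to $p^*\ge D\log d$.** For $p^*\le D$, Proposition 3.3 gives $\|S\|_{p,r}\lesssim1/\lambda\le\lambda/d\le1$, which suffices.

Suppose the proposition is known for $p^*=D\log d$, and let $D<p^*<D\log d$. Interpolate on the same side of $2$, with
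$$\frac1{p^*}=\frac\theta D+\frac{1-\theta}{D\log d},\qquad\text{so that}\qquad\theta\ge \frac D{p^*}-\frac1{\log d}.$$
Up to a constant, the resulting bound is $(\lambda\log d)^{1-\theta}$ for $p<2$, and the $r$-th root of this for $p>2$. This is as required, because
$$(\lambda\log d)^{1-\theta}\le\lambda\log d\cdot d^{-2\theta/3}\lesssim\lambda\log d\cdot\exp\Big(-\frac{2D\log d}{3p^*}\Big)\lesssim\frac{\lambda p^*}d.$$
From now on $p^*\ge D\log d$.

**A kernel estimate.** For $\delta>0$ let
$$\nu_\delta(z)=\frac{\min(1,d\delta/|z|)}{\omega\max(|z|,\delta/2)^d}.$$
Then $\|\nu_\delta\|_1=\frac1d+\log(2d)+1\lesssim\log d$. (A similar logarithm appears in [J].) If $|x-x'|\le\delta$, then
$$\sup_{t>\delta}|K_t(x-y)-K_t(x'-y)|\lesssim\lambda\big(\nu_\delta(x-y)+\nu_\delta(x'-y)\big).\tag{4.1}$$
For $|x-y|\ge2d\delta$ this follows from (2.2), since $\lambda\le d$. Otherwise both $|x-y|$ and $|x'-y|$ are at most $3d\delta$, and we use $|K_t(z)|\lesssim\lambda1_{|z|\ge\delta/2}/(\omega|z|^d)$.

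**Stopping cubes.** For a cube $Q$, let $Q^*$ be the concentric ball of radius $3\operatorname{diam}Q$. The unit ball has volume at most $(2\pi e/d)^{d/2}$, so
$$|Q^*|\le13^d|Q|\le H|Q|.$$

Let $w\ge0$ be bounded with compact support, and write $w(E)=\int_Ew$. For $j\in\mathbb Z$ let $\mathcal Q_j$ be the family of maximal dyadic cubes with $\langle w\rangle_Q>H^j$, and let $\Omega_j$ be their union. Then $w\le H^j$ a.e. outside $\Omega_j$. For $Q\in\mathcal Q_j$,
$$H^j<\langle w\rangle_Q\le2^dH^j\le H^{j+1},\qquad |Q\cap\Omega_{j+1}|\le H^{-j-1}w(Q)\le\tfrac12|Q|.\tag{4.2}$$

Let $0<\varepsilon\le2r/(D\log d)$, so that $H^\varepsilon\lesssim1$. With $M^{\rm dy}$ the dyadic maximal operator,
$$\sum_jH^{j\varepsilon}w(\Omega_j)\le\frac1{1-H^{-\varepsilon}}\int w\,(M^{\rm dy}w)^\varepsilon\lesssim\frac1{\varepsilon\, d\log d}\int w^{1+\varepsilon}.\tag{4.3}$$
The last step uses Hölder's inequality and Doob's bound $\|M^{\rm dy}\|_{1+\varepsilon}^\varepsilon\le(1+1/\varepsilon)^\varepsilon\le e$.

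**The case $p'\ge D\log d$.** Put $\varepsilon=p-1$, $w=|f|_r$ and $q=D'$. Then $1/D\le q-1\le2/D$ and $q-p\ge1/(2D)$. For each $j$ write $f=g_j+b_j$, and define $Z_j$, by
$$b_j=\sum_{Q\in\mathcal Q_{j+2}}(f-\langle f\rangle_Q)1_Q,\qquad Z_j=\bigcup_{Q\in\mathcal Q_{j+2}}Q^*.$$
We need three estimates.

First, $|Z_j|\le H|\Omega_{j+2}|\le H^{-j-1}w(\Omega_j)$.

Second, if $x\notin Q^*$, $y\in Q$ and $t\le\operatorname{diam}Q$, then $K_t(x-y)=0$. The cancellation of $b_j$ on each cube, (4.1) and Minkowski's inequality therefore give
$$\int_{\mathbb R^d\setminus Z_j}|Sb_j|_r\lesssim\lambda\log d\int|b_j|_r\lesssim\lambda\log d\;w(\Omega_j).$$

Third, $|g_j|_r\le H^{j+3}$ a.e. and $\int_{\Omega_j}|g_j|_r\le w(\Omega_j)$. Outside $\Omega_j$ we have $|g_j|_r=w\le H^j$. Since $H^{3(q-1)}\le d^{2/3}\le\lambda$, Proposition 3.3 gives
$$H^{j(1-q)}\|Sg_j\|_{q,r}^q\lesssim\lambda\, w(\Omega_j)+H^{j(1-q)}\int_{w\le H^j}w^q.$$

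For $u\ge0$ and $h>0$ we have $\int_h^\infty|\{u>\gamma\}|\,d\gamma=\int(u-h)_+\le h^{1-q}\int u^q$. Hence
$$\begin{aligned}\int_{H^j}^{H^{j+1}}|\{|Sf|_r>\gamma\}|\,d\gamma&\le H^{j+1}|Z_j|+2\int_{\mathbb R^d\setminus Z_j}|Sb_j|_r+2^qH^{j(1-q)}\|Sg_j\|^q_{q,r}\\&\lesssim\lambda\log d\;w(\Omega_j)+H^{j(1-q)}\int_{w\le H^j}w^q.\end{aligned}$$
On this interval $p\gamma^{p-1}\lesssim H^{j\varepsilon}$. Multiply by $H^{j\varepsilon}$ and sum over $j$. For the first term use (4.3). For the second, $H^{p-q}\le d^{-1/18}$, so $\sum_{j:H^j\ge w}H^{j(p-q)}\lesssim w^{p-q}$. We obtain
$$\|Sf\|_{p,r}^p\lesssim\Big(\frac{\lambda p'}d+1\Big)\|f\|_{p,r}^p.$$
Since $\lambda p'/d\gtrsim1$, this proves the claim.

**The case $p\ge D\log d$.** We prove a sparse bound, in the spirit of [Le]. Put $s=p/r$, $\sigma=D/r$ and $F=|f|_r^r$. Let $w\ge0$ be bounded and compactly supported, with $\|w\|_{s'}=1$, and put $\varepsilon=s'-1\le 2/s$. By duality it suffices to show that
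$$\int|Sf|_r^r\,w\lesssim\frac{\lambda s}d\|F\|_s.\tag{4.4}$$

Let $\tilde F(x)=\sup_{B\ni x}\langle F^\sigma\rangle_B^{1/\sigma}$, where the supremum is over all balls containing $x$. The uncentred maximal operator has norm at most $4\cdot3^d$ on $L^{s/\sigma}$, because $s/\sigma\ge2$. Since $\sigma\asymp d$, it follows that $\|\tilde F\|_s\lesssim\|F\|_s$.

Let $\delta_j(x)$ be the diameter of the cube of $\mathcal Q_j$ containing $x$, with $\delta_j(x)=0$ outside $\Omega_j$. For a.e. $x$ with $w(x)>0$, the intervals $(\delta_{j+1}(x),\delta_j(x)]$ cover $(0,\infty)$. If $x\in Q$ and $t\le\operatorname{diam}Q$, then $T_tf(x)=T_t(f1_{Q^*})(x)$. Hence
$$\int|Sf|_r^rw\le\sum_j\sum_{Q\in\mathcal Q_j}I_Q,\qquad I_Q=\int_Q\sum_i\sup_{t>\delta_{j+1}(x)}|T_t(f_i1_{Q^*})(x)|^r\,w(x)\,dx.$$

Fix $Q\in\mathcal Q_j$. Let $Q'\in\mathcal Q_{j+1}$ be contained in $Q$, let $\delta=\operatorname{diam}Q'$, and let $x,x'\in Q'$. Apply Hölder's inequality with respect to the measure $|K_t(x-y)-K_t(x'-y)|\,dy$, whose mass is at most $2\|\psi\|_1$, and then use (4.1). This gives
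$$\begin{aligned}\sum_i\sup_{t>\delta}|T_t(f_i1_{Q^*})(x)-T_t(f_i1_{Q^*})(x')|^r&\lesssim\lambda\big(\nu_\delta*F(x)+\nu_\delta*F(x')\big)\\&\lesssim\lambda\log d\,\inf_{Q'}\tilde F.\end{aligned}$$
For the last step, note that $\nu_\delta$ is a positive superposition of indicators of centred balls of radii $\tau\ge\delta/2$. For such $\tau$ we have $B(x,3\tau)\supset Q'$, so $\langle F\rangle_{B(x,\tau)}\le3^{d/\sigma}\inf_{Q'}\tilde F$.

Let $\tilde w$ be obtained from $w$ by replacing it by its mean on each $Q'\in\mathcal Q_{j+1}$. Averaging the last estimate over $x'\in Q'$, we get
$$I_Q\lesssim\int_Q|S(f1_{Q^*})|_r^r\,\tilde w+\lambda\log d\sum_{Q'\in\mathcal Q_{j+1},\,Q'\subset Q}w(Q')\inf_{Q'}\tilde F.$$
We have $\tilde w\le H^{j+2}\le H^2\langle w\rangle_Q$ and $\tilde w(Q)=w(Q)$. By Hölder's inequality and Proposition 3.3 at the exponent $D=r\sigma$, the first term is at most
$$w(Q)\Big(\frac{H^2}{|Q|}\int|S(f1_{Q^*})|_r^D\Big)^{1/\sigma}\lesssim w(Q)\,\lambda^{-r}H^{3/\sigma}\langle F^\sigma\rangle_{Q^*}^{1/\sigma}\le w(Q)\inf_Q\tilde F.$$
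Here we used $H^{3/\sigma}=d^{r/3}\le\lambda^r$.

Summing over the cubes and applying Hölder's inequality,
$$\begin{aligned}\int|Sf|_r^rw&\lesssim\lambda\log d\sum_{j}\sum_{Q\in\mathcal Q_j}w(Q)\inf_Q\tilde F\\&\le\lambda\log d\,\Big(\sum_{j,Q}|Q|\inf_Q\tilde F^s\Big)^{1/s}\Big(\sum_{j,Q}w(Q)\langle w\rangle_Q^\varepsilon\Big)^{1/s'}.\end{aligned}$$
The sets $Q\setminus\Omega_{j+1}$, for $Q\in\mathcal Q_j$ and $j\in\mathbb Z$, are pairwise disjoint. So by (4.2) the first bracketed factor is $\lesssim\|F\|_s$. By (4.2) and (4.3), the second is $\lesssim(s/(d\log d))^{1/s'}\lesssim s/(d\log d)$. This proves (4.4). ∎

**Proof of Theorem 2.** Fix a nonzero Schwartz function $\Theta\ge0$ with $\hat\Theta$ supported in $[-\frac12,\frac12]$, and put $\Theta_d(v)=d\,\Theta(dv)$. Since $e^{-|v|}\lesssim(\Theta*e^{-|\cdot|})(v)$, we have $\beta\lesssim\Theta_d*(de^{-d|\cdot|})$. By (2.1) and Lemma 2.1,
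$$Mf\lesssim T_*^{\Theta_d}|f|\lesssim\mathcal Nf+\sum_{\lambda\le d}S_\lambda|f|.$$
For $\lambda\le d$ we have $\lambda/m\le\min(1,\ \lambda/d+2\lambda^{-1/2})$. Hence $\sum_{\lambda\le d}(\lambda/m)^{1/r}\lesssim1$. The theorem follows from (2.3) and Proposition 4.1. ∎

## 5. Estimates at every frequency

From now on $S_\lambda$ is defined with $r=2$, and constants depend only on $k$. Put $c=c_0/12$ and
$$\Phi(\lambda)=\lambda^{-k}+\lambda^{-c\min(\lambda,d)/p^*}.$$

**Lemma 5.1.** *For all $d$ and $\lambda$:*

(a) *If $p\le2$, then $\|S_\lambda\|_{p,2}\lesssim p'(1+\lambda/d)\,\Phi(\lambda)$.*

(b) *If $p\ge2$, then $\|S_\lambda\|_p+p^{-1/2}\|S_\lambda\|_{p,2}\lesssim(1+\lambda/d)^{3/4}\,\Phi(\lambda)$.*

*Proof.* We have $1_{(-1/d,0)}\le(e/d)\beta$, and the support of $\psi_\lambda$ is covered by at most $1+d/\lambda$ intervals of length $1/d$. Hence $T_*^{|\psi_\lambda|}g\lesssim(1+\lambda/d)Mg$. Together with Hölder's inequality, this gives
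$$S_\lambda f\lesssim(1+\lambda/d)Mf,\qquad S_\lambda f\lesssim(1+\lambda/d)^{2/3}\big(M|f|^{3/2}\big)^{2/3}.$$
Theorem 2, with $r=2$ and with $r=4/3$, now yields
$$\begin{aligned}\|S_\lambda\|_{p,2}&\lesssim p'(1+\lambda/d)&&(p\le2),\\ \|S_\lambda\|_p+p^{-1/2}\|S_\lambda\|_{p,2}&\lesssim(1+\lambda/d)^{2/3}&&(p\ge2).\end{aligned}\tag{5.1}$$

Let $D=c_0\min(\lambda,d)$, and suppose first that $D\ge2$. If $p^*\le D$, apply Proposition 3.3. If $p^*>D$, interpolate on the same side of $2$ between (5.1) at $p_0^*=2p^*$ and Proposition 3.3 at $p_1^*=D$. The second endpoint has weight at least $D/(2p^*)$. So we gain a factor $\lambda^{-D/(2p^*)}\le\Phi(\lambda)$ over (5.1).

Suppose now that $D<2$. If $\lambda\le d$, then $\lambda\lesssim1$ and (5.1) suffices. Otherwise $cd\le1/6$ and $1+\lambda/d\asymp\lambda$. Then (b) follows from (5.1), because $\Phi(\lambda)\ge\lambda^{-1/12}$. For (a), interpolate between the first bound of (5.1) at $p_0'=2p'$ and the second at $p_1=2$. This gains a factor $\lambda^{-1/(3p')}\le\Phi(\lambda)$. ∎

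## 6. The factorization kernel

We use the known factorization ([KWZ2, Proposition 2.1], [KKW]; see also [KK, §1]). There is a radial function $b\in L^1(\mathbb R^d)$, depending only on $k$ and $d$, such that
$$R_P^tf=\big(t^{-d}b(\cdot/t)\big)*R_Pf$$
for all $P$ of degree $k$ and all $f\in L^p$. Write $b=K_1^\kappa$ with $\kappa\in L^1(\mathbb R)$. Then
$$R_P^*f=T_*^\kappa(R_Pf).\tag{6.1}$$
Put $a=k/2$ and $C_d=\dfrac{\Gamma(a+d/2)}{\Gamma(a)\Gamma(d/2)}\asymp d^a$.

**Lemma 6.1.** *With $z=iu/2$,*
$$\hat\kappa(u)=C_d\,\frac{\Gamma(a+z)}{\Gamma(1+z)}\,\frac{\Gamma(d/2-z)}{\Gamma(a+d/2-z)}.$$

*Proof.* Write $\hat b(\xi)=\int b(x)e^{-ix\cdot\xi}dx=h(|\xi|^2/4)$, and fix $P\ne0$. The multiplier of $R_P^1$ is $(-i)^kP(\xi/|\xi|)\hat b(\xi)$, and the kernel of $R^1_P$ is in $L^2$. Since $\hat b$ is radial, $b\in L^2$. Therefore the Mellin transform $\tilde h(z)=\int_0^\infty h(\tau)\tau^{z-1}d\tau$ and the integral $\int b(x)|x|^{-2z}dx$ converge absolutely for $0<\operatorname{Re}z<d/4$.

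Let $h_\alpha(\tau)=\Gamma(\alpha)^{-1}\int_0^\infty h(\tau s)s^{\alpha-1}e^{-s}ds$. For $f=\overline{P(x)}e^{-\tau|x|^2}$, Hecke's identity says that $\hat f$ is a multiple of $\overline{P(\xi)}e^{-|\xi|^2/(4\tau)}$. Computing $R_P^1f(0)/R_Pf(0)$ first by Fourier inversion and then from the definition gives the first identity below. The second is Parseval's formula.
$$h_{a+d/2}(\tau)=\frac1{\Gamma(a)}\int_\tau^\infty s^{a-1}e^{-s}ds,\qquad h_{d/2}(\tau)=\int b(x)e^{-\tau|x|^2}dx.$$
Taking Mellin transforms, we get
$$\tilde h(z)\frac{\Gamma(a+d/2-z)}{\Gamma(a+d/2)}=\frac{\Gamma(a+z)}{z\,\Gamma(a)},\qquad \tilde h(z)\frac{\Gamma(d/2-z)}{\Gamma(d/2)}=\Gamma(z)\int b(x)|x|^{-2z}dx.$$
Eliminate $\tilde h$ and let $z\to iu/2$. By dominated convergence the last integral tends to $\hat\kappa(u)$. ∎

Let $\iota=0$ for even $k$ and $\iota=1$ for odd $k$.

**Lemma 6.2.**

(a) $|\hat\kappa(u)|+(1+|u|)|\hat\kappa'(u)|\lesssim(1+|u|)^{a-1}(1+|u|/d)^{-a}$.

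(b) *If $k$ is even, then $\kappa=\mu*\beta$ for a measure $\mu$ with $\|\mu\|\lesssim d^{a-1}$.*

(c) *There are $c_1=c_1(k)\in(0,1/e)$ and a fixed sign such that*
$$\pm\kappa(v)\gtrsim d^a\Big(\log\frac1{d|v|}\Big)^\iota\qquad\text{for a.e. }v\in(-c_1/d,0).$$

*Proof.* Fix a real $\alpha$, and let $\operatorname{Re}s\ge\frac12$ and $\operatorname{Re}(s+\alpha)\ge\frac12$. By Stirling's formula, $\Gamma(s+\alpha)/\Gamma(s)=s^\alpha(1+O(1/|s|))$. This ratio has modulus $\asymp|s|^\alpha$ and logarithmic derivative $O(1/|s|)$. With Lemma 6.1 this gives (a), and also
$$\hat\kappa(u)=2C_d\,(i\operatorname{sgn}u)^{k-1}|u|^{-1}\big(1+O(d/|u|)\big),\qquad|u|\ge d.$$

For odd $k$, Fourier inversion in $L^2$ now yields
$$\kappa(v)=\pm\frac{2C_d}\pi\int_d^\infty\frac{\cos uv}u\,du+O(d^a).$$
For $d|v|\le1$ the integral equals $\log\frac1{d|v|}+O(1)$. This proves (c) for odd $k$.

For even $k$, Lemma 6.1 reads
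$$\hat\kappa(u)=\frac d{d-iu}\prod_{j=1}^{a-1}\frac{d+2j}{2j}\Big(-1+\frac{d+4j}{d+2j-iu}\Big).$$
Here $d/(d-iu)=\hat\beta(u)$, and $1/(d+2j-iu)$ is the Fourier transform of $e^{(d+2j)v}1_{v<0}$. Thus $\kappa=\pm C_d'(\beta+g*\beta)$ with $C_d'\asymp d^{a-1}$. The function $g$ is supported in $(-\infty,0]$ and satisfies $\|g\|_1\lesssim1$ and $\|g\|_\infty\lesssim d$. This gives (b). It also gives (c), because $|g*\beta(v)|\lesssim d^2|v|$. ∎

## 7. The upper bounds in Theorem 1

By (6.1) it suffices to bound $\|T_*^\kappa\|_p$ and $\|T^\kappa_*\|_{p,2}$. If $k=2$, then $\kappa=\beta$ and Theorem 2 applies. So assume $k\neq2$.

Put
$$X=p^*/\log p^*,\qquad\Psi(x)=\min\big(1,(X/x)^k\big).$$
If $x\ge X$, then $\log x\ge\frac12\log p^*$, so $x^{-cx/(2p^*)}\le e^{-cx/(4X)}$. Therefore, for all $x\ge1$,
$$x^{-k}+x^{-cx/(2p^*)}\lesssim\Psi(x),\qquad x^\alpha\Psi(x)\le X^{\alpha_+}\quad(\alpha\le k).\tag{7.1}$$
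In particular, $\Phi(\lambda)\lesssim\Psi(\min(\lambda,d))$.

Let $\kappa^{\rm hi}=\sum_{\lambda>d}\kappa^{[\lambda]}$ and $\mathcal T=T_*^{\kappa^{\rm hi}}$. By Lemmas 2.1 and 6.2(a),
$$T_*^\kappa f\lesssim\mathcal Nf+\sum_{\lambda\le d}\lambda^{a-1}S_\lambda f+\mathcal Tf,\qquad\mathcal Tf\lesssim d^a\sum_{\lambda>d}\lambda^{-1}S_\lambda f.$$
Since $a\ne1$, we have $\sum_\lambda\lambda^{a-1}\Psi(\lambda)\lesssim X^{(a-1)_+}$. By (2.3) and Lemma 5.1, the first two terms therefore have scalar norm $\lesssim p'X^{(a-1)_+}\lesssim\Lambda_k(p)$ and $\ell^2$-valued norm $\lesssim\sqrt p\,\Lambda_k(p)$. It remains to bound $\mathcal T$.

*The case $p>2$.* By Lemma 5.1(b),
$$\|\mathcal T\|_p+p^{-1/2}\|\mathcal T\|_{p,2}\lesssim d^a\Psi(d)\sum_{\lambda>d}\lambda^{-1}(\lambda/d)^{3/4}\lesssim d^{a-1}\Psi(d)\le X^{(a-1)_+}.$$

*The case $p\le2$.* Lemma 5.1(a) and summation of two geometric series give
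$$\|\mathcal T\|_{p,2}\lesssim p'\,d^{a-1}\Big(1+\frac{p'}d\Big)\big(d^{-k}+d^{-cd/p'}\big).\tag{7.2}$$
By (7.1) this is $\lesssim p'X^{(a-1)_+}+(p')^2X^{(a-2)_+}$. For odd $k$ that is $\lesssim\Lambda_k(p)$.

Let $k\ge4$ be even. If $p'\le2d$, then (7.2) and (7.1) give $\|\mathcal T\|_{p,2}\lesssim p'X^{a-1}$.

Suppose $p'>2d$. The function $\kappa-\kappa^{\rm hi}$ is the convolution of $\kappa$ with an $L^1$-normalized dilate of a fixed Schwartz function. So Lemma 6.2(b) and (2.1) give $\mathcal Tf\lesssim d^{a-1}Mf$. We now have two bounds:

- At $p_0'=2p'$, Theorem 2 gives $\|\mathcal T\|_{p_0,2}\lesssim p'd^{a-1}$.
- At $p_1'=2d$, (7.2) gives $\|\mathcal T\|_{p_1,2}\lesssim p'd^{a-1}d^{-c/2}$.

Interpolate between them. The second endpoint has weight at least $d/p'$, so by (7.1),
$$\|\mathcal T\|_{p,2}\lesssim p'd^{a-1}d^{-cd/(2p')}\lesssim p'X^{a-1}=\Lambda_k(p).$$
This proves all the upper bounds. ∎

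## 8. The lower bounds in Theorem 1

Let $d\ge2$ and $P=\operatorname{Re}(x_1+ix_2)^k$. The zero set of $P$ is a finite union of hyperplanes. Every function whose Fourier transform lies in $C_c^\infty(\{P\ne0\})$ belongs to $R_P(L^p)$.

These functions are dense in $L^p$. Indeed, if $g$ is Schwartz and $\theta$ is a unit vector, then the function with Fourier transform $\eta_1(\xi\cdot\theta/\varepsilon)\hat g(\xi)$ has $L^p$ norm $O(\varepsilon^{1/p'})$. So the hyperplanes can be removed from the spectrum one at a time.

By (6.1) it follows that, in every dimension $d\ge2$,
$$\mathsf B_k(p)\ge\|T_*^\kappa\|_p,\qquad\mathsf V_k(p)\ge\|T_*^\kappa\|_{p,2}.$$
We use only $d=k+1$ and $d=k+\lceil X\rceil$, where $X=p^*/\log p^*$. In both cases $d\log d\lesssim p^*$.

*The case $p>2$.* Let $f$ be the indicator of the shell $\{-\frac{2c_1}{3d}<\log|y|<-\frac{c_1}{3d}\}$, which has measure $\asymp\omega/d$. If $c_2=c_2(k)$ is small enough, then $\log|x-y|\in(-c_1/d,0)$ for all $|x|\le c_2/d$ and all $y$ in the shell. By Lemma 6.2(c),
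$$|T_1^\kappa f(x)|\gtrsim d^{a-1}\qquad(|x|\le c_2/d).$$

Put $f_j=f(e^{-j/d}\,\cdot)$ for $0\le j<n$. These functions have disjoint supports inside $B(0,e^{n/d})$. Each satisfies $T_*^\kappa f_j\gtrsim d^{a-1}$ on $B(0,c_2/d)$. Hence
$$\frac{\|(T_*^\kappa f_j)_j\|_{p,2}}{\|(f_j)_j\|_{p,2}}\gtrsim\sqrt n\,d^{a-1}(c_2/d)^{d/p}e^{-n/p}\gtrsim\sqrt n\,d^{a-1}e^{-n/p}.$$
Take $d=k+1$ if $a\le1$, and $d=k+\lceil X\rceil$ otherwise. Then $n=1$ gives $\mathsf B_k(p)\gtrsim\Lambda_k(p)$, and $n=\lceil p\rceil$ gives $\mathsf V_k(p)\gtrsim\sqrt p\,\Lambda_k(p)$.

*The case $p\le2$.* Let $f=1_{B(0,1)}$ and $R=(4d/c_1)^2$. For $|x|\ge R$ take $t=|x|+2$. If $|y|<1$, then $v=\log(|x-y|/t)$ lies in $[-4/|x|,0)$, so $d|v|\le c_1|x|^{-1/2}$. Also $|x-y|^{-d}\ge e^{-1}|x|^{-d}$. Lemma 6.2(c) gives
$$T_*^\kappa f(x)\gtrsim d^{a-1}(\log|x|)^\iota\,|x|^{-d}\qquad(|x|\ge R).$$

Substitute $s=d\log|x|$. Since $d\log R\lesssim p'$,
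$$\frac{\|T_*^\kappa f\|_p}{\|f\|_p}\gtrsim d^{a-1-\iota}\Big(\int_{d\log R}^\infty s^{\iota p}e^{-(p-1)s}\,ds\Big)^{1/p}\gtrsim d^{a-1-\iota}(p')^{\iota+1/p}\gtrsim d^{a-1-\iota}(p')^{1+\iota}.$$
Take $d=k+1$ if $a\le1+\iota$, and $d=k+\lceil X\rceil$ otherwise. Then
$$\mathsf V_k(p)\ge\mathsf B_k(p)\gtrsim(p')^{1+\iota}X^{(a-1-\iota)_+}=\Lambda_k(p).$$
This completes the proof of Theorem 1. All the examples have $d>k$, so the theorem also holds under the convention $d\ge k$ of [KWZ1, KWZ2]. ∎
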